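\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Compositions of rough singular integrals]{Sharp weighted bounds for compositions of rough singular integral operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal power of $[w]_{A_p}$, for every $p\in(1,\infty)$, in the $L^p(w)$ bound for a composition of $m\ge2$ homogeneous singular integrals with bounded angular parts. The power does not depend on $m$. For $p=2$ it is $5/2$, while the bound of Hu, Lai and Xue for two factors has power $3$. We also show that the composition maps $L^1(w)$ to $L^{1,\infty}(w)$ with the optimal bound $[w]_{A_1}^3$. Our examples show in addition that the $L^2(w)$ norm of a single rough singular integral can be as large as $[w]_{A_2}^{3/2}$, so the linear bound conjectured by Hyt\"onen, Roncal and Tapiola is false.
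\end{abstract}
\maketitle

\section{Introduction}

This paper determines how the weighted norms of a composition of rough singular integrals depend on the weight. Let $d\ge2$, and let $\Omega$ be homogeneous of degree zero and integrable on $S^{d-1}$, with mean value zero. Put
\[
T_\Omega f(x)={\rm p.v.}\int_{\R^d}\frac{\Omega(x-y)}{|x-y|^d}f(y)\,dy .
\]
For $\Omega\in L\log L(S^{d-1})$, this operator is bounded on $L^p$, $1<p<\infty$, by Calder\'on and Zygmund \cite{CZ1}, and is of weak type $(1,1)$ by Seeger \cite{Se}. For bounded $\Omega$ it is bounded on $L^p(w)$ when $w\in A_p$ \cite{DR}. Hyt\"onen, Roncal and Tapiola \cite{HRT} obtained the bound $[w]_{A_2}^2$ on $L^2(w)$ and conjectured that the bound is in fact linear. See \cite{CCDO,Le,LPRR} for later work, and \cite{Wu} for recent results on maximal truncations.

The study of compositions goes back to \cite{CZ2}. Quantitative weighted bounds for smooth kernels can be found in \cite{BB,Hu}. For rough kernels, the closest work to ours is that of Hu, Lai and Xue \cite{HLX}. They proved two estimates for $T=T_{\Omega_1}T_{\Omega_2}$ with $\Omega_1,\Omega_2\in L^\infty(S^{d-1})$.
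\begin{enumerate}[\quad(i)]
\item If $1<p<\infty$, $w\in A_p$ and $\sigma=w^{1-p'}$, then
\begin{equation}\label{old1}
\begin{split}
\|T\|_{L^p(w)}\lesssim{}&[w]_{A_p}^{\frac1p}\big([w]_{A_\infty}^{\frac1{p'}}+[\sigma]_{A_\infty}^{\frac1p}\big)\big([w]_{A_\infty}+[\sigma]_{A_\infty}\big)\\
&\times\min\{[w]_{A_\infty},[\sigma]_{A_\infty}\}.
\end{split}
\end{equation}
\item If $w\in A_1$ and $\lambda>0$, then
\begin{equation}\label{old2}
w(\{|Tf|>\lambda\})\lesssim[w]_{A_1}[w]_{A_\infty}^2\log({\rm e}+[w]_{A_\infty})\int\frac{|f|}{\lambda}\log\Big({\rm e}+\frac{|f|}{\lambda}\Big)w .
\end{equation}
\end{enumerate}
They left open whether these are optimal. Tan and Xue \cite{TX} later studied the composition on rearrangement invariant spaces, but we know of no improvement of \eqref{old1} or \eqref{old2}.

Our results are the following. In all three theorems $m\ge2$ and $T=T_{\Omega_1}\cdots T_{\Omega_m}$, where each $\Omega_i$ has mean value zero and $\|\Omega_i\|_{L^\infty(S^{d-1})}\le1$.

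\begin{theorem}\label{thmA}
Let $1<p<\infty$, $w\in A_p$ and $\sigma=w^{1-p'}$. Then
\begin{equation}\label{new1}
\|T\|_{L^p(w)}\lesssim[w]_{A_p}^{\frac1p}\Big([w]_{A_\infty}^{\frac1{p'}}[\sigma]_{A_\infty}^{\frac1p}+[w]_{A_\infty}^{\frac1p}[\sigma]_{A_\infty}^{\frac1{p'}}\Big)\min\{[w]_{A_\infty},[\sigma]_{A_\infty}\}.
\end{equation}
In particular,
\[
\|T\|_{L^p(w)}\lesssim[w]_{A_p}^{\alpha_p},\qquad \alpha_p=1+\frac1{p(p-1)}+\min\Big\{1,\frac1{p-1}\Big\}.
\]
\end{theorem}

\begin{remark}
By Young's inequality, the large bracket in \eqref{new1} is at most $[w]_{A_\infty}+[\sigma]_{A_\infty}$. So Theorem \ref{thmA} removes at least the whole factor $[w]_{A_\infty}^{1/p'}+[\sigma]_{A_\infty}^{1/p}$ from \eqref{old1}, and it allows any number of operators. For $p=2$ the power of $[w]_{A_2}$ drops from $3$ to $5/2$.
\end{remark}

\begin{theorem}\label{thmB}
For $w\in A_1$ and $\lambda>0$,
\[
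w(\{|Tf|>\lambda\})\lesssim[w]_{A_1}[w]_{A_\infty}^2\,\frac1\lambda\int_{\R^d}|f|w .
\]
\end{theorem}

\begin{remark}
Both logarithms in \eqref{old2} are thus unnecessary. A remark in the arXiv version of \cite{HLX} asserts, on the basis of \cite{PS}, that weak type $(1,1)$ fails for $T_{\Omega_1}T_{\Omega_2}$. However, \cite{PS} concerns two kernels with different homogeneities. In the present setting the unweighted weak type bound already follows by combining \cite{CZ2} and \cite{Se}. What is new in Theorem \ref{thmB} is the dependence on $w$.
\end{remark}

\begin{theorem}\label{thmC}
Fix $d\ge2$, $m\ge2$ and $1<p<\infty$, and let $A$ be sufficiently large.
\begin{enumerate}[\quad\rm(a)]
\item There are $T$ as above and $w$ with $[w]_{A_p}\le A$ and $\|T\|_{L^p(w)}\gtrsim A^{\alpha_p}$.
\item There are $T$ as above and $w$ with $[w]_{A_1}\le A$ and
\[
\|T\|_{L^1(w)\to L^{1,\infty}(w)}\gtrsim A^3 .
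\]
\item There are a mean zero $\Omega$ with $\|\Omega\|_\infty\le1$ and a weight $w$ with $[w]_{A_p}\le A$ and $\|T_\Omega\|_{L^p(w)}\gtrsim A^{1+\frac1{p(p-1)}}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Parts (a) and (b) show that the bounds $[w]_{A_p}^{\alpha_p}$ and $[w]_{A_1}^3$ are optimal. Part (c) disproves the conjecture of \cite{HRT}. By the uniform boundedness principle, there is even one bounded $\Omega$ for which the $L^2(w)$ norm is not $O([w]_{A_2})$. We do not determine the exact power for a single operator. For $p=2$ it lies between $3/2$ and $2$.
\end{remark}

Our approach is to treat $T$ as one singular integral. By \cite{CZ2}, $T=c\,\Id+T_\Omega$, and we show that $\Omega$ is exponentially integrable for every $m$. A stopping time argument of the type used in \cite{CCDO} then dominates $T_\Omega$ by a sparse form with coefficients of size $\min\{[w]_{A_\infty},[\sigma]_{A_\infty}\}^2$. Inserting this size alone would still give the power $3$ for $p=2$. The new point is that a coefficient can be large only where suitable majorants of the two functions gain entropy within a limited number of scales. Entropy increments telescope, so the coefficients satisfy better Carleson conditions with respect to $w$ and $\sigma$. For the lower bounds we concentrate $w$ and $\sigma$ near two interlaced lattices, and make the kernel large in all directions that join one lattice to the other.

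Section 2 fixes notation and collects known results. Sections 3 and 4 prove the endpoint and strong type estimates for exponentially integrable kernels. Section 5 studies the kernel of the composite operator. The three theorems are proved in Section 6.

\section{Preliminary}

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $d$, $p$ and $m$. The sphere carries its normalized measure, $\|U\|_{L^p(w)}$ is the norm of an operator $U$ on $L^p(w)$, and $\av{f,g}=\int fg$. For a cube $Q$ with side length $\ell(Q)$, put $\av{f}_Q=|Q|^{-1}\int_Qf$ and $\av{f}_{r,Q}=\av{|f|^r}_Q^{1/r}$. Let $M$ be the Hardy--Littlewood maximal operator and $M_rf=M(|f|^r)^{1/r}$. Infima of functions are essential infima. The weight constants are
\begin{gather*}
[w]_{A_p}=\sup_Q\av{w}_Q\av{w^{1-p'}}_Q^{p-1},\qquad [w]_{A_1}=\|Mw/w\|_\infty,\\
[w]_{A_\infty}=\sup_Q\frac1{w(Q)}\int_QM(w\chi_Q).
\end{gather*}
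Recall that $[w]_{A_\infty}\lesssim[w]_{A_p}\le[w]_{A_1}$ and $[\sigma]_{A_{p'}}=[w]_{A_p}^{1/(p-1)}$.

Let $\D$ be the standard dyadic grid, and let $P^{(s)}$ be the $s$-th ancestor of $P\in\D$. By the three lattice theorem \cite{LN}, the family $\{3Q:Q\in\D\}$ is the union of $3^d$ dyadic lattices $\D^1,\dots,\D^{3^d}$. We put $\D^0=\D$.

Define
\[
\|\Omega\|_{\exp}=\sup_{q\ge2}q^{-1}\|\Omega\|_{L^q(S^{d-1})}.
\]
If $\|\Omega\|_{\exp}\le1$, then $\int_{S^{d-1}}{\rm e}^{c|\Omega|}\lesssim1$ for an absolute $c>0$. Fix a smooth radial $\varphi\ge0$, supported in $\{1/4\le|x|\le1\}$, with $\sum_k\varphi(2^{-k}x)=1$ for $x\ne0$. Set
\[
K_k(x)=\Omega(x)|x|^{-d}\varphi(2^{-k}x),\qquad \widetilde K_k(x)=K_k(-x),
\]
and write $K_Q=K_k$ when $\ell(Q)=2^k$. If $f$ is supported in $Q$, then $K_Q*f$ is supported in $3Q$. When $\|\Omega\|_{\exp}\le1$, H\"older's inequality gives
\begin{equation}\label{size}
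\big(|K_Q|+|\widetilde K_Q|\big)*|\beta|(y)\lesssim q\av{\beta}_{q',3Q},\qquad y\in Q,\ q\ge2 .
\end{equation}

\begin{lemma}[see \cite{HP}]\label{RH}
If $w\in A_\infty$ and $1<r\le1+1/(2^{11+d}[w]_{A_\infty})$, then $\av{w}_{r,Q}\le2\av{w}_Q$ for every cube $Q$.
\end{lemma}

\begin{lemma}\label{known}
Let $\Omega\in L^4(S^{d-1})$, with mean value zero in {\rm(ii)} and {\rm(iii)}.
\begin{enumerate}[\quad\rm(i)]
\item The operator $M_\Omega f=\sup_k|K_k|*|f|$ is of weak type $(1,1)$ with norm $\lesssim\|\Omega\|_2$.
\item $\|T_\Omega f\|_q\lesssim q\|\Omega\|_2\|f\|_q$ for $2\le q<\infty$.
\item $|\av{T_\Omega f,g}|\lesssim\|\Omega\|_4\int M_{3/2}f\,Mg$ for $f,g\in L^2$.
\end{enumerate}
\end{lemma}

Part (i) is due to Christ and Rubio de Francia \cite{CR}. Part (ii) follows from the weak type theorem of \cite{Se} by Marcinkiewicz interpolation and duality. Part (iii) follows from the $(1,3/2)$ sparse bound of \cite[Theorem A]{CCDO}, applied to the adjoint.

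\begin{lemma}[see \cite{Se}]\label{seeger}
There is $\delta=\delta(d)\in(0,1)$ with the following property. Let $\|\Omega\|_2\le2$, with no cancellation assumed. Let $\{P\}\subset\D$ be disjoint cubes, and let $b_P$ be supported in $P$, with $\int b_P=0$, $\|b_P\|_1\le\lambda|P|$ and $\sum_P\|b_P\|_1<\infty$. Then for $s\ge1$ we can write $\sum_PK_{P^{(s)}}*b_P=F^1+F^2$ with
\[
\|F^1\|_1\lesssim2^{-\delta s}\sum_P\|b_P\|_1,\qquad\|F^2\|_2^2\lesssim2^{-2\delta s}\lambda\sum_P\|b_P\|_1 .
\]
In particular, if all the $P^{(s)}$ lie in one cube $R\in\D$, then
\begin{equation}\label{seegerloc}
\Big\|\sum_PK_{P^{(s)}}*b_P\Big\|_1\lesssim2^{-\delta s}\lambda|R| .
\end{equation}
\end{lemma}

\begin{proof}
For bounded $\Omega$, Propositions 1 and 2 of \cite{Se} give the decomposition with some exponent $\delta_0>0$ and with additional factors $\|\Omega\|_\infty$ and $\|\Omega\|_\infty^2$. Apply this to $\Omega\chi_{\{|\Omega|\le2^{\delta_0s/2}\}}$. The rest of $\Omega$ has $L^1$ norm at most $4\cdot2^{-\delta_0s/2}$, and we put its contribution into $F^1$. So $\delta=\delta_0/2$ works. For \eqref{seegerloc}, use the Cauchy--Schwarz inequality on $3R$, which contains the support of the sum.
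\end{proof}

\begin{lemma}[see \cite{LSU} and \cite{COV}]\label{twoweight}
Let $1<p<\infty$, let $w,\sigma$ be weights, and let $\tau_Q\ge0$ be indexed by a dyadic lattice.
\begin{enumerate}[\quad\rm(i)]
\item The norm of $\phi\mapsto\sum_Q\tau_Q\av{\phi\sigma}_Q\chi_Q$ from $L^p(\sigma)$ to $L^p(w)$ is comparable to the sum of
\[
\sup_{Q_0}\sigma(Q_0)^{-1/p}\Big\|\sum_{Q\subset Q_0}\tau_Q\av{\sigma}_Q\chi_Q\Big\|_{L^p(w)}
\]
and the same quantity with $(p,w,\sigma)$ replaced by $(p',\sigma,w)$.
\item $\displaystyle\Big\|\sum_Q\tau_Q\chi_Q\Big\|_{L^p(w)}^p\approx\sum_Q\tau_Qw(Q)\Big(\frac1{w(Q)}\sum_{Q'\subset Q}\tau_{Q'}w(Q')\Big)^{p-1}$.
\end{enumerate}
\end{lemma}

\section{Endpoint estimates for exponentially integrable kernels}

The proof in this section follows the usual scheme for weighted weak type bounds. The good part is treated as in \cite{LOP}. For the bad part we split according to the size of the weight, an idea that goes back to \cite{Va,FS}; see also \cite{LPRR}.

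\begin{theorem}\label{weak}
Let $\Omega$ have mean value zero and $\|\Omega\|_{\exp}\le1$. For $w\in A_1$ and $\lambda>0$,
\[
w(\{|T_\Omega f|>\lambda\})\lesssim[w]_{A_1}[w]_{A_\infty}^2\lambda^{-1}\|f\|_{L^1(w)} .
\]
\end{theorem}

\begin{proof}
We may assume that $\lambda=1$ and that $f$ is bounded with compact support. Take $r=1+1/(2^{11+d}[w]_{A_\infty})$, so that $M_rw\le2[w]_{A_1}w$. It suffices to prove the bound $r'^2\int|f|M_rw$.

Let $f=f_0+\sum_Pb_P$ be the dyadic Calder\'on--Zygmund decomposition at height $1$, and let $E=\bigcup_P3P$. Then $w(E)\lesssim\int|f|Mw$.

\emph{The good part.} Put $\widetilde w=w\chi_{E^c}$ and $W=M_r\widetilde w$. The Coifman--Rochberg theorem gives $MW\lesssim r'W$. Hence $\|M_{3/2}f_0\|_{L^2(W)}^2\lesssim r'\|f_0\|_{L^2(W)}^2$ by the Fefferman--Stein inequality. By H\"older's inequality, $M(g\widetilde w^{1/2})\le W^{1/2}M_{(2r)'}g$. Also $\|M_{(2r)'}g\|_2^2\lesssim r'\|g\|_2^2$. Lemma \ref{known}(iii) and duality now give
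\[
\int|T_\Omega f_0|^2\widetilde w\lesssim r'^2\int|f_0|^2W\lesssim r'^2\int|f|M_rw .
\]
In the last step we used that $|f_0|\lesssim1$, and that $W$ is comparable to a constant on each $P$ because $\widetilde w$ vanishes on $3P$.

\emph{The bad part.} By a limiting argument we may assume that there are finitely many $P$. Let $\mathcal P_j$ consist of the $P$ with $2^{j-1}<\inf_PM_rw\le2^j$. Put
\[
\Psi_{s,j}=\sum_{P\in\mathcal P_j}K_{P^{(s)}}*b_P,\qquad\Sigma=\sum_j2^j\sum_{P\in\mathcal P_j}\|b_P\|_1\lesssim\int|f|M_rw .
\]
Outside $E$ we have $T_\Omega(\sum_Pb_P)=\sum_{s\ge1}\sum_j\Psi_{s,j}$. Let $t_{s,j}=2^{j+\delta s/2}$, $O_{s,j}=\{w>t_{s,j}\}$ and $q=(r+1)/(r-1)$. For $P\in\mathcal P_j$ we have $\av{w}_{r,3P^{(s)}}\le2^j$, and therefore $\av{w\chi_{O_{s,j}}}_{q',3P^{(s)}}\le2^j2^{-\delta s/(2q)}$. By \eqref{size},
\[
\sum_{s,j}\|\Psi_{s,j}\chi_{O_{s,j}}\|_{L^1(w)}\lesssim q\sum_s2^{-\delta s/(2q)}\,\Sigma\lesssim r'^2\Sigma .
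\]

Next write $\Psi_{s,j}=F^1_{s,j}+F^2_{s,j}$ as in Lemma \ref{seeger}. Then
\[
\sum_{s,j}\|F^1_{s,j}\chi_{O_{s,j}^c}\|_{L^1(w)}\le\sum_{s,j}t_{s,j}\|F^1_{s,j}\|_1\lesssim\Sigma .
\]
For fixed $s$ and $x$, the sum of $w(x)/t_{s,j}$ over the $j$ with $x\notin O_{s,j}$ is at most $2$. So the Cauchy--Schwarz inequality gives
\[
\Big\|\sum_jF^2_{s,j}\chi_{O_{s,j}^c}\Big\|_{L^2(w)}^2\le2\sum_jt_{s,j}\|F^2_{s,j}\|_2^2\lesssim2^{-\delta s}\Sigma .
\]
Sum in $s$ by Minkowski's inequality. Chebyshev's inequality, applied to each of the four pieces, completes the proof.
\end{proof}

\section{Sparse forms with Carleson coefficients}

In this section we prove \eqref{new1} for exponentially integrable kernels. For a nonnegative sequence $\tau$ indexed by a dyadic lattice and a weight $\mu$, put
\[
[\tau]_\mu=\sup_{Q_0}\frac1{\mu(Q_0)}\sum_{Q\subset Q_0}\tau_Q\mu(Q).
\]
Thus $[\tau]_1$ refers to Lebesgue measure. The first lemma is the testing argument of Hyt\"onen and Li \cite{HL}, carried out for general coefficients.

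\begin{lemma}\label{carleson}
Let $w\in A_p$, $\sigma=w^{1-p'}$ and $u,v\ge0$. Then
\[
\sum_Q\tau_Q\av{u}_Q\av{v}_Q|Q|\lesssim[w]_{A_p}^{\frac1p}\Big([\tau]_1^{\frac1{p'}}[\tau]_\sigma^{\frac1p}+[\tau]_1^{\frac1p}[\tau]_w^{\frac1{p'}}\Big)\|u\|_{L^p(w)}\|v\|_{L^{p'}(\sigma)} .
\]
\end{lemma}

\begin{proof}
For $0\le\gamma<1$ and any weight $\mu$, the layer cake formula and Kolmogorov's inequality give
\[
\sum_{Q'\subset Q}\tau_{Q'}\av{\mu}_{Q'}^\gamma|Q'|\le[\tau]_1\int_QM(\mu\chi_Q)^\gamma\lesssim_\gamma[\tau]_1\av{\mu}_Q^\gamma|Q| .
\]
Let $A=[w]_{A_p}$. On each $Q'$ use $\av{\sigma}\av{w}\le A\av{\sigma}^{2-p}$ if $p\le2$, and $\av{\sigma}\av{w}\le A^{p'-1}\av{w}^{2-p'}$ if $p\ge2$. In the first case use also $(\av{w}_Q\av{\sigma}_Q^{p-1})^{2-p}\le A^{2-p}$. In both cases we obtain
\[
\av{w}_Q\Big(\frac1{w(Q)}\sum_{Q'\subset Q}\tau_{Q'}\av{\sigma}_{Q'}w(Q')\Big)^{p-1}\lesssim A[\tau]_1^{p-1}.
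\]
By Lemma \ref{twoweight}(ii),
\[
\Big\|\sum_{Q\subset Q_0}\tau_Q\av{\sigma}_Q\chi_Q\Big\|_{L^p(w)}^p\lesssim A[\tau]_1^{p-1}[\tau]_\sigma\,\sigma(Q_0).
\]
The same holds for $(p',\sigma,w)$, and Lemma \ref{twoweight}(i) applies.
\end{proof}

Let $N\ge1$ be an integer. We say that a weight $u$ belongs to $RH(N)$ if $\av{u}_{1+1/N,Q}\le C_*\av{u}_Q$ for all $Q\in\D$. Here $C_*=C_*(d,p)$ is the constant produced by the next lemma. The inequality then holds for the triples $3Q$ as well, with constant $3^dC_*$. If $Q$ is a dyadic cube or a triple, then
\begin{gather}
\av{u\chi_{\{u>t\}}}_{(2N+1)',Q}\lesssim t^{-1/(3N)}\qquad\text{if }\av{u}_Q\lesssim1\text{ and }t\ge1,\label{tail}\\
\int_QM(u\chi_Q)\lesssim Nu(Q),\qquad\int_Qu\log\frac u{\av{u}_Q}\lesssim Nu(Q).\label{LlogL}
\end{gather}
These follow from Chebyshev's inequality, the $L^{1+1/N}$ bound for $M$, and Jensen's inequality, respectively.

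\begin{lemma}\label{majorant}
Let $w\in A_p$ and $0\ne f\in L^p(w)$. There is a weight $u\ge|f|$ such that
\begin{enumerate}[\quad\rm(i)]
\item $\|u\|_{L^p(w)}\lesssim\|f\|_{L^p(w)}$;
\item $u\in RH(N)$ for every $N\ge C(d,p)[\sigma]_{A_\infty}$;
\item $[\tau]_\sigma\lesssim[\tau]_u$ for every sequence $\tau$ indexed by one of the $\D^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the Rubio de Francia algorithm. Let $\rho=(1+p)/2$, and let $\mathcal M$ be the sum of the $\sigma$-weighted dyadic maximal operators of $\D^0,\dots,\D^{3^d}$. Its norm on $L^{p/\rho}(\sigma)$ is at most some $B=B(d,p)$. Define
\[
\eta^\rho=\sum_{n\ge0}(2B)^{-n}\mathcal M^n\big((|f|/\sigma)^\rho\big),\qquad u=\eta\sigma .
\]
Then $u\ge|f|$ and (i) holds. Moreover $\mathcal M(\eta^\rho)\le2B\eta^\rho$, so
\begin{equation}\label{A1}
\Big(\frac1{\sigma(Q)}\int_Q\eta^\rho\sigma\Big)^{1/\rho}\lesssim\inf_Q\eta,\qquad Q\in\bigcup_j\D^j .
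\end{equation}
For $Q\subset Q_0$ this gives
\[
\frac{\sigma(Q)}{\sigma(Q_0)}\le\frac{u(Q)}{\sigma(Q_0)\inf_{Q_0}\eta}\lesssim\frac{u(Q)}{u(Q_0)},
\]
which proves (iii). For (ii), let $r=1+1/N$ and $t=\rho/r$. If $C(d,p)$ is large, then $t'\lesssim1$ and Lemma \ref{RH} applies to $\sigma$ with exponent $1+t'/N$. By H\"older's inequality and \eqref{A1},
\[
\av{u^r}_Q\le\av{\eta^\rho\sigma}_Q^{1/t}\av{\sigma^{1+t'/N}}_Q^{1/t'}\lesssim\big(\inf_Q\eta\big)^r\av{\sigma}_Q^r\le\av{u}_Q^r.\qedhere
\]
\end{proof}

For $I\in\D$ and an integer $J\ge0$, let $E_{I,J}u$ be the function on $I$ obtained by averaging $u$ over the dyadic subcubes of side $2^{-J}\ell(I)$. Define
\[
\Ent_J(u,I)=\int_IE_{I,J}u\,\log\frac{E_{I,J}u}{\av{u}_I}\ \ge0 .
\]
This quantity is homogeneous of degree one in $u$. The next lemma is a version of the classical summation conditions for $A_\infty$ weights; compare \cite{Bu}.

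\begin{lemma}\label{telescope}
If $u\in RH(N)$ and $I_0\in\D$, then
\[
\sum_{I\in\D,\,I\subset I_0}\Ent_J(u,I)\lesssim JN\,u(I_0).
\]
\end{lemma}

\begin{proof}
By Jensen's inequality, the numbers $e_j=\Ent_j(u,I_0)$ are nondecreasing and at most $\int_{I_0}u\log(u/\av{u}_{I_0})$. The cubes of side $2^{-j}\ell(I_0)$ contribute exactly $e_{j+J}-e_j$. Sum in $j$ and use \eqref{LlogL}.
\end{proof}

We now bound the action of a single scale of the kernel by the entropy.

\begin{lemma}\label{onescale}
Let $\|\Omega\|_{\exp}\le1$, $\Gamma\ge1$, $0<c\le1$, and let $J$ be an integer with $2^{\delta J/8}\ge4\Gamma$. Let $I\in\D$, and let $D$ be a union of dyadic subcubes of $I$ of side $2^{-J}\ell(I)$. Suppose that $u$ is a weight and
\[
\av{u}_I\le\Gamma,\qquad0\le\alpha\le(u+\Gamma)\chi_D,\qquad0\le\beta\le2^{\delta J/4},\qquad\av{\beta}_{3I}\le\Gamma .
\]
If $\psi=|K_I|*\beta$ or $\psi=|\widetilde K_I|*\beta$, then
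\[
\int\alpha\psi\lesssim_{\Gamma,c}\Ent_J(u,I)+\int_D({\rm e}^{c\psi}-1)+2^{-\delta J/2}|I| .
\]
\end{lemma}

\begin{proof}
Constants here may depend on $\Gamma$ and $c$. Put $\bar\alpha=E_{I,J}\alpha$, $\bar u=E_{I,J}u$ and
\[
Y=\int_I\bar\alpha\log^+\frac{\bar\alpha}{4\Gamma}.
\]
Where $\bar\alpha>4\Gamma$, we have $\bar u>3\Gamma\ge3\av{u}_I$ and $\bar\alpha\le2\bar u$. The function $t\log t-t+1$ is nonnegative, and it is comparable to $t\log t$ for $t\ge3$. Taking $t=\bar u/\av{u}_I$ and integrating, we get $Y\lesssim\Ent_J(u,I)$.

Let $D_1=\{\bar\alpha>2^{\delta J/4}\}$. By \eqref{size} with $q=J$,
\[
\psi\lesssim J\|\beta\|_\infty^{1/J}\av{\beta}_{3I}^{1-1/J}\lesssim J\quad\text{on }I .
\]
Hence $\int_{D_1}\alpha\psi\lesssim J\int_{D_1}\bar\alpha\lesssim Y$.

The function $(\alpha-\bar\alpha)\chi_{I\setminus D_1}$ is a sum of mean zero pieces as in Lemma \ref{seeger}, with $s=J$ and $\lambda=2\cdot2^{\delta J/4}$. Move the convolution onto this function, and apply \eqref{seegerloc} to $|\Omega|$ or its reflection. This gives
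\[
\Big|\int_{I\setminus D_1}(\alpha-\bar\alpha)\psi\Big|\lesssim\|\beta\|_\infty2^{-\delta J}2^{\delta J/4}|I|\le2^{-\delta J/2}|I| .
\]
Finally, $xy\le x\log^+x+{\rm e}^y-1$ for $x,y\ge0$. With $x=\bar\alpha/(4\Gamma)$ and $y=c\psi$ we obtain $\int_D\bar\alpha\psi\lesssim Y+\int_D({\rm e}^{c\psi}-1)$.
\end{proof}

The following theorem is the main step of the paper. Its stopping time scheme comes from \cite{CCDO}, and a splitting of the second function by amplitude is also used in \cite{Wu}. The new part is \eqref{Cuv}.

\begin{theorem}\label{decomp}
Let $\Omega$ have mean value zero and $\|\Omega\|_{\exp}\le1$. Let $u\in RH(N_1)$ and $v\in RH(N_2)$, where $N_1\ge N_2$. Let $f,g$ be bounded and compactly supported, with $|f|\le u$ and $|g|\le v$. Then there are numbers $\theta_{l,R}\ge0$, for $l\ge0$ and $R\in\D$, such that
\begin{equation}\label{dom}
|\av{T_\Omega f,g}|\lesssim\sum_{l\ge0}\sum_{R\in\D}\theta_{l,R}\av{u}_{3R}\av{v}_{3R}|3R| ,
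\end{equation}
and for all $l\ge0$ and $Q_0\in\D$,
\begin{align}
\sum_{3R\subset3Q_0}\theta_{l,R}|3R|&\lesssim(l+1)2^{-l/3}N_2^2\,|3Q_0|,\label{Cleb}\\
\sum_{3R\subset3Q_0}\theta_{l,R}\,\mu(3R)&\lesssim(l+1)N_1N_2\,\mu(3Q_0),\qquad\mu\in\{u,v\}.\label{Cuv}
\end{align}
\end{theorem}

\begin{proof}
\emph{Step 1: stopping cubes.} For $R\in\D$ of side $2^k$, let $T_R$ be principal value convolution with $\sum_{j\le k}K_j$. Let $\phi$ be bounded and supported in $R$. Then $T_R\phi$ is supported in $3R$, and there it differs from $T_\Omega\phi$ by $O(\|\phi\|_\infty)$. So Lemma \ref{known}(ii) gives
\begin{equation}\label{trunc}
\|T_R\phi\|_q\lesssim q\|\phi\|_\infty|R|^{1/q},\qquad q\ge2 .
\end{equation}
After splitting $f$ into $2^d$ pieces, we may assume that $f$ is supported in a cube $R_0\in\D$ so large that $\av{T_\Omega f,g}=\av{T_{R_0}f,g}$.

Given $R\in\D$, let $\mathcal P(R)$ be the family of maximal dyadic $P\subset R$ with
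\[
\av{u}_{3P}>\Gamma_0\av{u}_{3R}\quad\text{or}\quad\av{v}_{3P}>\Gamma_0\av{v}_{3R}.
\]
By the weak type bound for $M$, we can fix $\Gamma_0=\Gamma_0(d)>1$ so that $\sum_P|P|\le|R|/2$. Starting from $R_0$ and iterating, we obtain a family $\mathcal S$. The sets $E_R=R\setminus\bigcup\mathcal P(R)$, $R\in\mathcal S$, are disjoint and satisfy $|E_R|\ge|R|/2$. Therefore
\begin{equation}\label{sparse}
\sum_{R\in\mathcal S,\,3R\subset3Q_0}\mu(3R)\lesssim\int_{3Q_0}M(\mu\chi_{3Q_0})
\end{equation}
for every weight $\mu$. By \eqref{trunc}, the total contribution of the $n$-th generation tends to zero as $n\to\infty$. Hence $\av{T_\Omega f,g}=\sum_{R\in\mathcal S}\Lambda_R(f)$, where
\[
\Lambda_R(f)=\av{T_R(f\chi_R),g}-\sum_{P\in\mathcal P(R)}\av{T_P(f\chi_P),g}.
\]

\emph{Step 2: reduction to a positive form.} Fix $R\in\mathcal S$. In Steps 2--5 we divide $f,u$ by $\av{u}_{3R}$ and $g,v$ by $\av{v}_{3R}$, so that both averages equal $1$. The letter $P$ denotes members of $\mathcal P(R)$. Put $\Gamma=6^d\Gamma_0$. Suppose that $Q\subset R$ is dyadic and is not strictly contained in any $P$. Then the averages of $u$ and $v$ are at most $\Gamma$ over $3Q$, and also over each of the $3^d$ dyadic cubes that form $3Q$.

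Write $f\chi_R=f_0+\sum_Pb_P$ with $b_P=(f-\av{f}_P)\chi_P$, and put $a=\sum_P|b_P|$. Then
\[
|f_0|\le\Gamma,\qquad a\le u+\Gamma,\qquad\int_Pa\le2\Gamma|P| .
\]
By \eqref{trunc} with $q=N_2+1$ and the reverse H\"older inequality for $v$,
\[
|\Lambda_R(f_0)|\lesssim N_2\Big(|R|\av{v}_{q',3R}+\sum_P|P|\av{v}_{q',3P}\Big)\lesssim N_2|R| .
\]
The series $\sum_Pb_P$ converges in $L^2$, and
\[
\Lambda_R(b_P)=\sum_{s\ge1:\,P^{(s)}\subset R}\av{K_{P^{(s)}}*b_P,g}.
\]
Sum this over finitely many $P$. For each $s$, split $g$ according to whether $v\le2^{\delta s/2}$ or not. By \eqref{seegerloc}, the first part contributes $O(2^{-\delta s/2}|R|)$. Passing to the limit, we get $|\Lambda_R(f)|\lesssim N_2|R|+X$, where
\[
X=\sum_P\sum_{s\ge1:\,P^{(s)}\subset R}\int_P\int_{\{v>2^{\delta s/2}\}}|K_{P^{(s)}}(x-y)|\,v(x)\,a(y)\,dx\,dy .
\]

Write $X=\sum_{l\ge1}X_l$. Here $X_l$ is the part of $X$ on which $l$ is the least positive integer with
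\[
u(y)\le2^{lN_1}\quad\text{and}\quad v(x)\le2^{lN_2}.
\]
Only $s\le S:=\lceil2lN_2/\delta\rceil$ occurs in $X_l$. For $R\in\mathcal S$ define $\theta_{0,R}=N_2$ and $\theta_{l,R}=X_l/|R|$, and set $\theta_{l,R}=0$ for $R\notin\mathcal S$. Then \eqref{dom} holds. For $l=0$, \eqref{Cleb} and \eqref{Cuv} follow from \eqref{sparse} and \eqref{LlogL}. From now on $l\ge1$ is fixed.

\emph{Step 3: size of the coefficients.} By \eqref{size} with $q=2N_2+1$, the $x$-integral in $X$ is $O(N_2)$. On the domain of $X_l$ with $l\ge2$, we have $v(x)>2^{(l-1)N_2}$ or $u(y)>2^{(l-1)N_1}$. In the first case, \eqref{size} and \eqref{tail} bound the $x$-integral by $C2^{-l/3}N_2$. In the second case $a\lesssim u$, and \eqref{tail} bounds the integral of $a$ over that part of $P$ by $C2^{-l/3}|P|$. Summing over $P$ and $s\le S$ gives
\[
\theta_{l,R}\lesssim l\,2^{-l/3}N_2^2 .
\]
Together with \eqref{sparse} for $\mu=1$, this proves \eqref{Cleb}.

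\emph{Step 4: the entropy of $u$.} Let $\mathcal C(R)$ be the set of cubes $P^{(s)}\subset R$ with $1\le s\le S$. For $Q\in\mathcal C(R)$, let $D_Q$ be the union of the $P\subset Q$ with $\ell(P)\ge2^{-S}\ell(Q)$. Then
\begin{equation}\label{count}
\sum_{Q\in\mathcal C(R)}\chi_{D_Q}\le S\chi_R,\qquad\sum_{Q\in\mathcal C(R)}|Q|\lesssim2^{dS}|R| .
\end{equation}
Put $a_Q=a\chi_{D_Q}\chi_{\{u\le2^{lN_1}\}}$ and $v_l=v\chi_{\{v\le2^{lN_2}\}}$. We have
\begin{equation}\label{Xl}
X_l\le\sum_{Q\in\mathcal C(R)}\iint|K_Q(x-y)|\,v_l(x)\,a_Q(y)\,dx\,dy .
\end{equation}
For $i=1,2$ let $J_i=C_1lN_i$, where the integer $C_1=C_1(d)$ is so large that
\[
\delta J_i/2\ge dS,\qquad2^{\delta J_i/8}\ge4\Gamma,\qquad2^{lN_i}+\Gamma\le2^{\delta J_i/4}.
\]
The hypothesis $N_1\ge N_2$ is used here. In particular $J_2\ge S$.

Apply Lemma \ref{onescale} to each term of \eqref{Xl}, with $I=Q$, $D=D_Q$, $J=J_2$, $\alpha=a_Q$, $\beta=v_l$ and $\psi_Q=|\widetilde K_Q|*v_l$. By \eqref{count},
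\[
X_l\lesssim\sum_{Q\in\mathcal C(R)}\Ent_{J_2}(u,Q)+S\int_R{\rm e}^{c\psi^*}+|R|,\qquad\psi^*=\sup_{Q\in\mathcal C(R)}\psi_Q\chi_Q .
\]
For $t\ge1$, let $\Omega_t$ be the reflection of $\Omega\chi_{\{|\Omega|>t\}}$. Then $\|\Omega_t\|_2\lesssim{\rm e}^{-c't}$ for an absolute $c'>0$. Since $\av{v}_{3Q}\le\Gamma$ for $Q\in\mathcal C(R)$, we have $\psi^*\le C_2t+M_{\Omega_t}(v\chi_{3R})$ with $C_2=C_2(d)$. Lemma \ref{known}(i) gives
\[
|\{\psi^*>(C_2+1)t\}|\lesssim{\rm e}^{-c't}|R| .
\]
So $\int_R{\rm e}^{c\psi^*}\lesssim|R|$ if $c=c(d)$ is small. Undoing the normalization, we obtain
\begin{equation}\label{entu}
\theta_{l,R}\,u(3R)\lesssim lN_2\,u(3R)+\sum_{Q\in\mathcal C(R)}\Ent_{J_2}(u,Q).
\end{equation}

\emph{Step 5: the entropy of $v$.} Return to \eqref{Xl}. For $Q\in\mathcal C(R)$, let $I$ run over the $3^d$ dyadic cubes that form $3Q$. Apply Lemma \ref{onescale} with $v$ in place of $u$, and with $D=I$, $J=J_1$, $\alpha=v\chi_I$, $\beta=a_Q$ and $\psi=|K_Q|*a_Q$.

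The function $\Phi(t)={\rm e}^t-1$ is convex and vanishes at $0$. The measure $a_Q\,dy/(2\Gamma|Q|)$ has mass at most $|D_Q|/|Q|\le1$. Hence, for small $c=c(d)$, Jensen's inequality and the exponential integrability of $\Omega$ give
\[
\int\Phi(c\psi)\le\frac{|D_Q|}{|Q|}\int\Phi\big(2c\Gamma|Q||K_Q(x)|\big)\,dx\lesssim|D_Q| .
\]
Using \eqref{count} and undoing the normalization, we obtain
\begin{equation}\label{entv}
\theta_{l,R}\,v(3R)\lesssim lN_2\,v(3R)+\sum_{Q\in\mathcal C(R)}\ \sum_{\substack{I\in\D,\ I\subset3Q\\ \ell(I)=\ell(Q)}}\Ent_{J_1}(v,I).
\end{equation}

\emph{Step 6: summation.} If $Q\in\mathcal C(R)$, then $R$ is the smallest member of $\mathcal S$ containing $Q$. So the families $\mathcal C(R)$ are disjoint, and each $I$ occurs at most $3^d$ times in \eqref{entv} as $R$ varies. If $3R\subset3Q_0$, then all these $Q$ and $I$ are subcubes of the $3^d$ dyadic cubes that form $3Q_0$. Sum \eqref{entu} and \eqref{entv} over such $R$, and use \eqref{sparse}, \eqref{LlogL} and Lemma \ref{telescope}. The two sums are bounded by constant multiples of
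\[
(lN_2N_1+J_2N_1)\,u(3Q_0)\quad\text{and}\quad(lN_2^2+J_1N_2)\,v(3Q_0).
\]
This proves \eqref{Cuv}.
\end{proof}

\begin{corollary}\label{strong}
If $\Omega$ has mean value zero and $\|\Omega\|_{\exp}\le1$, then $T_\Omega$ satisfies \eqref{new1}.
\end{corollary}

\begin{proof}
The right side of \eqref{new1} does not change when $(p,w)$ is replaced by $(p',\sigma)$. By duality we may therefore assume that $[\sigma]_{A_\infty}\ge[w]_{A_\infty}$. Let $f,g\neq0$ be bounded and compactly supported. Apply Lemma \ref{majorant} to $f\in L^p(w)$ and to $g\in L^{p'}(\sigma)$. We get majorants $u\in RH(N_1)$ and $v\in RH(N_2)$, with $N_1\ge N_2$, $N_1\approx[\sigma]_{A_\infty}$ and $N_2\approx[w]_{A_\infty}$.

Take the coefficients from Theorem \ref{decomp}. For fixed $l$ and $1\le j\le3^d$, define $\tau$ on $\D^j$ by $\tau_{3R}=\theta_{l,R}$. By \eqref{Cleb}, \eqref{Cuv} and Lemma \ref{majorant}(iii),
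\[
[\tau]_1\lesssim(l+1)2^{-l/3}N_2^2,\qquad[\tau]_\sigma+[\tau]_w\lesssim(l+1)N_1N_2 .
\]
Apply Lemma \ref{carleson} and sum over $j$ and $l$. The result is
\[
|\av{T_\Omega f,g}|\lesssim[w]_{A_p}^{\frac1p}\Big(N_2^{\frac2{p'}}(N_1N_2)^{\frac1p}+N_2^{\frac2p}(N_1N_2)^{\frac1{p'}}\Big)\|f\|_{L^p(w)}\|g\|_{L^{p'}(\sigma)} .
\]
The bracket equals $N_2(N_2^{1/p'}N_1^{1/p}+N_2^{1/p}N_1^{1/p'})$, as required.
\end{proof}

\section{The kernel of the composite operator}

Let $\mathfrak A$ be the set of operators $U=c\,\Id+T_\Omega$, where $\Omega$ has mean value zero and lies in $L^q(S^{d-1})$ for all $q<\infty$. Calder\'on and Zygmund \cite{CZ2} proved that, for each $q\in(1,\infty)$, the operators $c\,\Id+T_\Omega$ with mean zero $\Omega\in L^q$ form a commutative algebra. They also proved that the norm $|c|+\|\Omega\|_q$ is submultiplicative up to a constant depending on $d$ and $q$. In particular, $\mathfrak A$ is an algebra.

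We write $k_U(x)=\Omega(x)|x|^{-d}$. The function $x_nk_U$, $1\le n\le d$, belongs to $L^a+L^b$ whenever $1<a<d'<b<\infty$. So every member of $\mathfrak A$ can be applied to it.

\begin{lemma}\label{leibniz}
For $U,V\in\mathfrak A$, we have $x_nk_{UV}=U(x_nk_V)+V(x_nk_U)$ almost everywhere.
\end{lemma}

\begin{proof}
Let $X$ be multiplication by $x_n$. For $\phi\in C_c^\infty$ we have $[X,U]\phi=(x_nk_U)*\phi$, and likewise for $V$ and $UV$. The function $V\phi$ is smooth and lies in $L^t$ for all $t\in(1,\infty)$. Also $XV\phi=VX\phi+(x_nk_V)*\phi\in L^b$. By inserting smooth cutoffs and passing to the limit, we see that the formula for $[X,U]$ holds for $V\phi$ as well. Hence
\[
(x_nk_{UV})*\phi=[X,U]V\phi+U[X,V]\phi=\big(V(x_nk_U)+U(x_nk_V)\big)*\phi .\qedhere
\]
\end{proof}

\begin{lemma}\label{expL}
Let $m\ge1$, and let $\Omega_1,\dots,\Omega_m$ have mean value zero and $\|\Omega_i\|_\infty\le1$. Then $T_{\Omega_1}\cdots T_{\Omega_m}=c\,\Id+T_\Omega$ with $|c|+\|\Omega\|_{\exp}\lesssim1$.
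\end{lemma}

\begin{proof}
The bound $|c|+\|\Omega\|_2\lesssim1$ is part of the theorem of \cite{CZ2}. For the other bound we use induction on $m$, the case $m=1$ being trivial. Let $T$ be the product, let $U_i=\prod_{j\ne i}T_{\Omega_j}$, and let $k_i=\Omega_i(x)|x|^{-d}$. Repeated use of Lemma \ref{leibniz} gives
\[
x_nk_T=\sum_{i=1}^mU_i(x_nk_i).
\]
We estimate each term in $L^q(\{1<|x|<2\})$ for $q\ge4$. The function $x_nk_i\chi_{\{|x|>1/2\}}$ has $L^q$ norm $O(1)$, so it contributes $O(q)$ by Lemma \ref{known}(ii). The function $x_nk_i\chi_{\{|x|\le1/2\}}$ has $L^1$ norm $O(1)$. On the annulus, $U_i$ acts on it by convolution with $k_{U_i}\chi_{\{1/2<|x|<5/2\}}$. By induction this kernel has $L^q$ norm $O(q)$. Summing over $n$, we get $\|\Omega\|_q\lesssim q$.
\end{proof}

The next lemma shows that the composite kernel can be large on any prescribed thin set of directions. Let $\mathcal R_j$ be the Riesz transforms, with kernels $c_dx_j|x|^{-d-1}$, $c_d>0$.

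\begin{lemma}\label{large}
Let $0<100\rho<r<1$, and let $\Theta\subset S^{d-1}$ be an $r$-separated set. There are mean zero $V_1,\dots,V_d$ with $\|V_j\|_\infty\le1$ such that
\[
\sum_j\mathcal R_jT_{V_j}=c\,\Id+T_\Omega,\qquad\|\Omega\|_\infty\lesssim\log(1/\rho),
\]
and
\[
\Omega(x)\ge c_1\log(1/\rho)-c_2\log(2/r)\quad\text{for a.e. }x\in S^{d-1}\text{ with }{\rm dist}(x,\Theta)\le\rho .
\]
Here $c_1,c_2>0$ depend only on $d$.
\end{lemma}

\begin{proof}
Fix a Lipschitz function $0\le\eta\le1$ that equals $1$ on $[0,1/4]$ and $0$ on $[1/2,\infty)$. If $y\in S^{d-1}$ lies within $r/2$ of some $\theta\in\Theta$, put $y^\perp=y-(y\cdot\theta)\theta$ and
\[
V(y)=-\eta\Big(\frac{|y-\theta|}r\Big)\frac{y^\perp}{\max\{|y^\perp|,\rho\}} .
\]
Put $V=0$ elsewhere on the sphere, and extend $V=(V_1,\dots,V_d)$ homogeneously of degree zero. Then $|V|\le1$, and $V$ has Lipschitz constant $O(1/\rho)$ on the sphere. It has mean value zero, because on each cap it is odd under $y^\perp\mapsto-y^\perp$.

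Apply Lemma \ref{leibniz} to $\mathcal R_jT_{V_j}$ at a point $x\in S^{d-1}$, multiply by $x_n$, and sum over $n$ and $j$. The terms in which $T_{V_j}$ acts are $O(1)$, since $y_nk_{\mathcal R_j}(y)$ is smooth away from $0$ and is $O(|y|^{1-d})$. In the other terms, $(x\cdot y)|y|^{-d}=1+O(|x-y|)$ for $|x-y|<1/2$, and the region $|x-y|\ge1/2$ contributes $O(1)$. By the Lipschitz bound, so does the region $|x-y|\le\rho$. Thus
\[
\Omega(x)=c_d\int_{\rho<|x-y|<1/2}\frac{(x-y)\cdot V(y)}{|x-y|^{d+1}}\,dy+O(1).
\]
This gives the upper bound.

Now let $|x-\theta|\le\rho$. The region $|x-y|>r/20$ contributes $O(\log(2/r))$. On the remaining region $V(y)=-y^\perp/\max\{|y^\perp|,\rho|y|\}$, and so
\[
(x-y)\cdot V(y)=\frac{|y^\perp|^2-x^\perp\cdot y^\perp}{\max\{|y^\perp|,\rho|y|\}}\ge|(x-y)^\perp|-4\rho .
\]
The integral over this region is therefore at least $c_1\log(r/\rho)-C$.
\end{proof}

\section{Proof of Theorems}

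\begin{proof}[Proof of Theorem \ref{thmA}]
Estimate \eqref{new1} follows from Lemma \ref{expL} and Corollary \ref{strong}. Put $A=[w]_{A_p}$, and insert $[w]_{A_\infty}\lesssim A$ and $[\sigma]_{A_\infty}\lesssim A^{1/(p-1)}$. The bracket in \eqref{new1} is at most a constant times $A^{\frac1{p'}+\frac1{p(p-1)}}+A^{\frac2p}$. The first exponent is at least the second, because $(p-2)^2\ge0$. This gives the power $\alpha_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Combine Lemma \ref{expL} and Theorem \ref{weak}.
\end{proof}

The weights in Theorem \ref{thmC} come from the following construction. A \emph{tower of height $H\ge1$} is a sequence $\mathcal G_0,\dots,\mathcal G_H$ of finite families of disjoint cubes. The family $\mathcal G_{j+1}$ is obtained by replacing each $W\in\mathcal G_j$ by the concentric cube $\frac12W$, which may then be divided into equal subcubes. Let $G_j=\bigcup\mathcal G_j$. The \emph{profile} of the tower is
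\[
\Xi=\sum_{j=0}^{H-1}2^{dj}\chi_{G_j}+H2^{dH}\chi_{G_H}.
\]

\begin{lemma}\label{tower}
For every tower of height $H$, we have $M\Xi\lesssim H(1+\Xi)$.
\end{lemma}

\begin{proof}
It suffices to show that $M(2^{dj}\chi_{G_j})(x)\lesssim1+\Xi(x)$ for each $j$. This is clear if $j=0$ or $x\in G_{j-1}$. Otherwise let $i<j$ be the least index with $x\notin G_i$, so that $2^{di}\lesssim1+\Xi(x)$. Suppose a cube $I\ni x$ meets $G_j\cap W$ for some $W\in\mathcal G_i$. Then $I$ meets both $\frac12W$ and the complement of $W$, so $W\subset9I$. Since $|G_j\cap W|=2^{-d(j-i)}|W|$, we get $2^{dj}|I\cap G_j|\le2^{di}|9I|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We have $\alpha_{p'}=(p-1)\alpha_p$, and the exponent in (c) satisfies the same relation. So by duality we may assume that $1<p\le2$. Let $L=L(d)$ be a large integer, fixed in Step 3. Let $\nu$ be a large integer, let $B\ge1$ be an integer, and put
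\[
n=2^\nu,\qquad h=L\nu,\qquad H=hB .
\]

\emph{Step 1: the sets.} Let $\mathcal G_0$ be the division of $[0,1)^d$ into $n^d$ equal cubes. Build a tower of height $H$, dividing $\frac12W$ into $n^d$ equal cubes exactly when $j+1$ is a multiple of $h$. Let $\Xi$ be its profile. Note that $|G_j|=2^{-dj}$.

For $0\le i<B$, we call the members of $\mathcal G_{ih}$ \emph{cells of generation $i$}. They come in blocks of $n^d$ cells, each block being the division of one cube. For a cell $Q$ of generation $i$,
\begin{equation}\label{density}
G_H\cap Q\subset2^{-h}Q,\qquad|G_H\cap Q|=2^{-d(H-ih)}|Q| .
\end{equation}
Let $Z_Q$ be the cube of side $\ell(Q)/16$ whose center is obtained by shifting the center of $Q$ by $\frac38\ell(Q)e_1$. Then $3Z_Q\subset Q\setminus\frac12Q$. So the cubes $3Z_Q$, over all generations, are disjoint from each other and from $G_H$. On $3Z_Q$ the function $1+\Xi$ is constant and comparable to $2^{dih}$.

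Let $\zeta_Q$ be the profile of the tower $\{Z_Q\},\{\frac12Z_Q\},\dots,\{2^{-h}Z_Q\}$ of height $h$. Put $F_Q=2^{-h}Z_Q$ and $\zeta=\sum_Q\zeta_Q$. Then $\int\zeta_Q=2h|Z_Q|$, and $\zeta\ge h2^{dh}$ on $F_Q$.

\emph{Step 2: the weights.} Define
\[
w=(1+\zeta/h)(1+\Xi)^{1-p},\qquad w_1=1+\zeta .
\]
We claim that
\begin{equation}\label{char}
[w]_{A_p}\lesssim h+H^{p-1},\qquad[w_1]_{A_1}\lesssim h .
\end{equation}
Let $I$ be any cube. Suppose first that $I$ meets some $Z_Q$ with $\ell(Z_Q)\ge\ell(I)$. Then $I\subset3Z_Q$, so on $I$ the function $\Xi$ is constant and $\zeta=\zeta_Q$. By Lemma \ref{tower}, both $1+\zeta_Q/h$ and $1+\zeta_Q$ have $A_1$ constant $O(h)$. This gives the required bounds on $I$.

Otherwise every $Z_Q$ that meets $I$ lies in $3I$, and so $\av{\zeta}_I\lesssim h$. This settles $w_1$. It also gives $\av{w}_I\lesssim\big(\inf_I(1+\Xi)\big)^{1-p}$. Since $w^{1-p'}\le1+\Xi$, Lemma \ref{tower} gives $\av{w^{1-p'}}_I\lesssim H\inf_I(1+\Xi)$. This proves \eqref{char}.

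\emph{Step 3: the operator.} Let $\Theta$ be the set of directions of the vectors $8z+3e_1$, where $z\in\mathbb Z^d$ and $|z|_\infty<n$. These are integer vectors of length $O(n)$. If two of them are not parallel, their wedge product has norm at least $1$. So $\Theta$ is $r$-separated with $r=c\,n^{-2}$, $c=c(d)$.

Apply Lemma \ref{large} with this $r$ and with $\rho=C_32^{-h}$, where $C_3=C_3(d)$ is large. Call the resulting operator $U=\sum_j\mathcal R_jT_{V_j}=c\,\Id+T_\Omega$. If $L$ is large enough, then
\[
\|\Omega\|_\infty\lesssim h,\qquad\Omega\gtrsim h\ \text{ within distance $\rho$ of }\Theta .
\]
Fix such an $L$, so that $\nu\approx h$. Let $f=\chi_{G_H}$. We claim that for every cell $Q$ of generation $i$,
\begin{equation}\label{lower}
Uf(x)=T_\Omega f(x)\gtrsim h^22^{-d(H-ih)},\qquad x\in F_Q .
\end{equation}
The equality holds because $f$ vanishes near $F_Q$.

Let $Q'$ be a cell in the block of $Q$, and let $y\in G_H\cap Q'$. By \eqref{density},
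\[
x-y=\ell(Q)\big(z+\tfrac38e_1+O(2^{-h})\big),
\]
where $\ell(Q)z$ is the difference of the centers of $Q$ and $Q'$. So the direction of $x-y$ is within $\rho$ of $\Theta$. As $Q'$ varies, $z$ runs over a set that contains the lattice points of a cube of side $n/2-1$ with a vertex at $0$. The block therefore contributes at least a constant times
\[
h\,2^{-d(H-ih)}\sum_z|z+\tfrac38e_1|^{-d}\gtrsim h\nu\,2^{-d(H-ih)} .
\]

For any other $y\in G_H$, there is a generation $i'<i$ in which $x$ and $y$ lie in different cells of one block. Both points lie in the central $2^{-h}$-parts of these cells, so $|x-y|$ is comparable to the distance between the centers. By \eqref{density}, all such $y$ contribute at most a constant times
\[
\|\Omega\|_\infty\,\nu\sum_{i'<i}2^{-d(H-i'h)}\lesssim2^{-dh}\,h\nu\,2^{-d(H-ih)} .
\]
This is negligible for large $\nu$, and \eqref{lower} follows.

\emph{Step 4: the norms.} Take $B=\lceil h^{(2-p)/(p-1)}\rceil$. Then $H\approx h^{1/(p-1)}$, and $[w]_{A_p}\lesssim h$ by \eqref{char}. For a cell $Q$ of generation $i$ we have $w(F_Q)\gtrsim2^{dih(1-p)}|Q|$. These cells have total measure $2^{-dih}$. So by \eqref{lower}, each of the $B$ generations contributes at least $c\,h^{2p}2^{-dHp}$ to $\int|Uf|^pw$. On the other hand,
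\[
\int|f|^pw\approx(H2^{dH})^{1-p}2^{-dH}=H^{1-p}2^{-dHp}.
\]
Hence
\[
\|U\|_{L^p(w)}\gtrsim h^2(BH^{p-1})^{1/p}=h^{2-\frac1p}H\approx h^{2+\frac1{p(p-1)}}=h^{\alpha_p}.
\]
The same lower bound holds for $T_\Omega$. Dividing $\Omega$ by $\|\Omega\|_\infty\lesssim h$ and choosing $\nu$ with $h$ a small multiple of $A$, we obtain (c).

For the endpoint take $B=1$. Then $\|f\|_{L^1(w_1)}=2^{-dh}$. By \eqref{lower}, $Uf\gtrsim h^22^{-dh}$ on $\bigcup_QF_Q$, and this set has $w_1$-measure $\gtrsim h$. Therefore
\[
\|U\|_{L^1(w_1)\to L^{1,\infty}(w_1)}\gtrsim h^3 .
\]

It remains to replace $U$ by a product of exactly $m$ operators. For $m=2$, one of the $d$ terms $\mathcal R_jT_{V_j}$ satisfies the same lower bound as $U$, up to a constant. For $m>2$ we use the identity
\[
\mathcal R_j=\frac d{1-d}\sum_{i=1}^d\mathcal R_i\Big(\mathcal R_i\mathcal R_j+\frac{\delta_{ij}}d\,\Id\Big).
\]
The operator in parentheses is a singular integral whose angular part is a spherical harmonic of degree two. Applying the identity $m-2$ times, we write $U$ as a linear combination of $O(1)$ products of $m$ operators with bounded mean zero angular parts. All coefficients and all $L^\infty$ norms are $O(1)$. In each of the two estimates, one of these products satisfies the same lower bound as $U$, up to a constant. Normalizing the angular parts and taking $h$ to be a small multiple of $A$ proves (a) and (b).
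\end{proof}

\end{document}
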